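# Rational points and intrinsic approximation in Cantor sets of dimension at least one half

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be the middle-third Cantor set and $d=\log 2/\log 3$. We prove that $K$ contains $O_\varepsilon(T^{d+\varepsilon})$ rationals of denominator at most $T$, as conjectured by Broderick, Fishman and Reich. We deduce the conjectured Hausdorff dimension of the set of points that are $\psi$-approximable by rationals of $K$. This was previously known for denominators with a bounded number of prime factors. Both results hold for every attractor of maps $x\mapsto (x+a_i)/b$, with integers $a_i,b$, that has empty interior and dimension at least $1/2$. In smaller dimension we obtain partial results.

## 1. Introduction

Fix an integer $b\ge2$ and a finite set of at least two integers $a_1,a_2,\dots$. Let $K\subset\mathbb R$ be the attractor of the maps $f_i(x)=(x+a_i)/b$. Overlaps are allowed. We assume that $K$ has empty interior, and put $d=\dim_HK$.

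Write $\operatorname{den}(r)$ for the reduced denominator of a rational $r$. For a non-increasing $\psi:\mathbb N\to(0,\infty)$, set

$$N_K(T)=\#\{r\in K\cap\mathbb Q:\operatorname{den}(r)\le T\},\qquad \delta_\psi=\liminf_{q\to\infty}\frac{-\log\psi(q)}{\log q},$$

$$E_\psi=\{x\in K:\ |x-r|\le\psi(\operatorname{den}(r))\text{ for infinitely many }r\in K\cap\mathbb Q\}.$$

Mahler [Ma] asked how well points of the middle-third Cantor set can be approximated by rationals in that set. The expected answer (see [FS, TWW, Da]) is

$$\dim_HE_\psi=\frac{d}{\max\{1,\delta_\psi\}}.\tag{1}$$

Broderick, Fishman and Reich [BFR] conjectured that

$$N_K(T)\ll_\varepsilon T^{d+\varepsilon}.\tag{2}$$

They also conjectured that $E_\psi$ is null for the natural measure on $K$ whenever $\psi(q)=q^{-\delta}$ with $\delta>1$. Their two conjectures are stated for all missing-digit sets in [CVY].

### Previous results

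* Daviaud [Da, Theorem 1.1] proved (1) when the approximating rationals are restricted to denominators with at most $R$ distinct prime factors, for any fixed $R\ge\omega(b)+\omega(b-1)$. Here $\omega$ counts distinct prime factors. Without that restriction, [Da] proves the lower bound in (1), and proves the upper bound assuming a conjecture on multiplicative orders. That conjecture is false; see Section 7.
* Levesley, Salp and Velani [LSV] treated denominators that are powers of $3$. The papers [FS, TWW, Ba] treat a different, "intrinsic" height.
* For missing-digit sets, $T^d\log T\ll N_K(T)\ll T^{2d}$; see [RSTW, Sc] and the account in [CVY]. Chow, Varjú and Yu [CVY] improved the upper bound to $T^{2d-\varrho}$ when one digit is missing and $b\ge5$, and in two cases with $b=4$. Their exponent exceeds $1$.
* The measure conjecture was proved by Weiss [We] for $\delta>2$, and in [CVY] for $\delta\ge2-\varrho$ for the sets just listed.

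### New results

**Theorem 1.** *For every $\varepsilon>0$,*
$$N_K(T)\ll_{K,\varepsilon}T^{\max\{d,1/2\}+\varepsilon}.$$
*If $d\ge1/2$, then (1) holds for every non-increasing $\psi$, with no restriction on denominators. If $d<1/2$ and $\delta_\psi\geq 1$, then $d/\delta_\psi\le\dim_HE_\psi\le 1/(2\delta_\psi)$.*

Thus all three conjectures hold for the middle-third Cantor set, and for every proper missing-digit set of dimension at least $1/2$. For the middle-third set, the exponent $2d=1.26\ldots$ is replaced by the optimal $d=0.63\ldots$.

For $d<1/2$ we do not prove (1) or (2) in full, but we can weaken Daviaud's restriction. For $q$ coprime to $b$, let $\ell(q)$ be the multiplicative order of $b$ modulo $q$. Call a prime $p\nmid b$ **$\alpha$-crowded** if more than $p^\alpha$ primes $p'\le p$ satisfy $\ell(p')=\ell(p)$. Let $\mathcal N(\alpha,R)$ be the set of positive integers with at most $R$ distinct $\alpha$-crowded prime factors. The other prime factors are unrestricted.

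Primes of order $n$ divide $b^n-1$ and are congruent to $1$ modulo $n$. Hence $p$ can be $\alpha$-crowded only if $p^\alpha/\log_2b<\ell(p)<p^{1-\alpha}$. If $n\ge b$, the primes of order $n$ exceed $b$, so at most $\min\{n,p/n\}\le\sqrt p$ of them are at most $p$. Therefore only finitely many primes are $\frac12$-crowded, and

$$\mathcal N(\tfrac12,R)=\mathbb N\quad\text{for $R$ large in terms of $b$}.\tag{3}$$

**Theorem 2.** *For any $d$ and any $R\ge\omega(b-1)$, formula (1) holds when the approximating rationals are restricted to denominators in $\mathcal N(d,R)$.*

The set $\mathcal N(d,R)$ contains every integer with at most $R$ distinct prime factors. If $\omega(b^n-1)\le n^d$ for all large $n$, then $\mathcal N(d,R)=\mathbb N$ for large $R$.

Both theorems follow from a counting result on $\mathbb T=\mathbb R/\mathbb Z$.

**Theorem 3.** *Let $S\subsetneq\mathbb T$ be closed and nonempty, with $bS\subset S$ and upper box dimension $d$. Fix $\alpha\in[0,1]$, $R\ge0$ and $\varepsilon>0$. The number of rational points of $S$ with denominator in $\mathcal N(\alpha,R)\cap[1,T]$ is $O(T^{\max\{d,\alpha\}+\varepsilon})$. These points have $O(T^{\alpha+\varepsilon})$ distinct denominators.*

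### Outline

We factor each denominator as $q=uv$. The primes of $v$ have their orders in a sparse set, apart from a negligible class. The factor $u$ is built up in small pieces along a divisibility chain of periods.

Section 4 shows by a martingale argument that $v$ almost determines $u$. Section 3 finds a divisor $w_1$ of $v$ that almost determines $v$, and shows that $q$ has at most about $(q/w_1)^d$ numerators. There are at most about $U^\alpha$ choices of $w_1\approx U$. The total is therefore at most about $\max_UU^\alpha(T/U)^d$.

Several devices are borrowed. Lemma 2.2 is essentially [Da, Theorem 3.1]. Lemmas 2.4 and 2.5 are standard in Bourgain's sum-product work. Proposition 3.1 is in the spirit of entropy growth under convolution [LMP, Ho]. Averaging over moduli by the divisor bound is also used in [CVY]. Step 1 of Proposition 4.2 combines decorrelation by conditioning [RT] with the energy pigeonholing of the strong regularity lemma [AFKS].

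## 2. Preliminaries

In Sections 2–5, $S$ and $d$ are as in Theorem 3. Write $e(x)=e^{2\pi ix}$ and $\mathbb T[q]=\frac1q\mathbb Z/\mathbb Z$. Let $\{x\}\in[0,1)$ be the representative of $x\in\mathbb T$. Shannon entropy and mutual information, in natural logarithms, are denoted by $H$ and $I(\cdot\,;\cdot)$. The **signed sum** of $x_1,\dots,x_{2s}$ is
$$x_1+\dots+x_s-x_{s+1}-\dots-x_{2s}.$$

The notation $o(1)$ refers to $T\to\infty$. It may depend on $b$, $S$ and fixed parameters, but it is uniform in the moduli and random variables considered. We use the divisor bound $\tau(n)\ll_\varepsilon n^\varepsilon$ freely.

Let $\mathcal D(T)$ be the set of $q\le T$, coprime to $b$, that are reduced denominators of points of $S$. For $(q,b)=1$, $x\in\mathbb T[q]$ and $0<\lambda<1$, put

$$F(x)=\frac1{\ell(q)}\sum_{n=0}^{\ell(q)-1}e(b^nx),\qquad \Sigma_\lambda(q)=\{x\in\mathbb T[q]:|F(x)|\ge\lambda\}.$$

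The value $F(x)$ does not depend on the choice of $q$, and $F(bx)=F(x)$.

We use two published bounds for exponential sums over multiplicative subgroups, applied to the subgroup generated by $b$.

**(B1)** (Bourgain [Bo].) *Let $\gamma,c>0$. If $q$ is sufficiently large, $\ell(q)\ge q^\gamma$ and $(a,q)=1$, then $|F(a/q)|<c$.*

**(B2)** (Bourgain–Glibichuk–Konyagin [BGK].) *For each $\gamma>0$ there is $\eta>0$ such that $|F(a/p)|\le p^{-\eta}$ whenever $p$ is a sufficiently large prime, $\ell(p)\ge p^\gamma$ and $p\nmid a$.*

**Lemma 2.1.** *There are $h_0\in\mathbb N$ and $c\in(0,1)$ such that every probability measure $\mu$ on $S$ has $|\int e(hx)\,d\mu(x)|\ge c$ for some $1\le h\le h_0$.*

*Proof.* Otherwise some weak limit of measures on $S$ has all its nonconstant Fourier coefficients equal to zero. This limit is Lebesgue measure, which is not supported on $S$. ∎

The constants $h_0$ and $c$ are fixed from now on.

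**Lemma 2.2.** *If $q\in\mathcal D(T)$, then $\ell(q)\le T^{o(1)}$.*

*Proof.* Let $x\in S$ have denominator $q$. Lemma 2.1, applied to the orbit of $x$, gives $h\le h_0$ with $|F(hx)|\ge c$. The denominator of $hx$ is $q'=q/(q,h)$, so $\ell(q')\le T^{o(1)}$ by (B1). The kernel of $(\mathbb Z/q)^\times\to(\mathbb Z/q')^\times$ has at most $h_0$ elements. Hence $\ell(q)\le h_0\ell(q')$. ∎

**Lemma 2.3.** *Let $0<\varepsilon<1$.*

*(a) If $n\ne0$ and $\log|n|\ll(\log T)^{1+\varepsilon}$, then at most $T^{\varepsilon+o(1)}$ integers in $[1,T]$ are composed of primes dividing $n$. In particular, there are at most $T^{o(1)}$ such integers if $|n|\le T^{O(1)}$.*

*(b) Suppose a set of primes has at most $Cx^\beta$ elements up to $x$, for all $x\ge1$, where $\beta\ge0$. Then $O_{C,\beta,\varepsilon}(U^{\beta+\varepsilon})$ integers in $[1,U]$ are composed of these primes.*

*Proof.* For $t>0$, Rankin's trick bounds the number of integers up to $U$ composed of primes from a set $\mathcal P$ by
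$$U^t\prod_{p\in\mathcal P}(1-p^{-t})^{-1}\le U^t\exp\Big(O_t\Big(\sum_{p\in\mathcal P}p^{-t}\Big)\Big).$$
In (a), take $t=\varepsilon$. The sum is $\ll_\varepsilon\omega(n)^{1-\varepsilon}\ll(\log T)^{1-\varepsilon^2}$. In (b), take $t=\beta+\varepsilon$. The sum is then bounded. ∎

**Lemma 2.4.** *Let $X_1,\dots,X_{2s}$ be independent and identically distributed in $\Sigma_\lambda(q)$. Put $\lambda'=\lambda^{2s}/2$. Their signed sum $Y$ lies in $\Sigma_{\lambda'}(q)$ with probability at least $\lambda'$.*

*Proof.* Choose $\theta(x)$ of modulus one with $\theta(x)F(x)=|F(x)|$. Averaging over $n$ modulo $\ell(q)$ and using Jensen's inequality gives
$$\lambda^{2s}\le\operatorname*{avg}_n\big|\mathbb E\,\theta(X_1)e(b^nX_1)\big|^{2s}\le\mathbb E|F(Y)|.$$
The second inequality follows by expanding the power. Finally, $\mathbb E|F(Y)|\le\lambda'+\mathbb P(|F(Y)|\ge\lambda')$. ∎

Let $A$ be a nonempty subset of a finite product $\Omega_1\times\dots\times\Omega_k$. A **branch set of level $j$** is the set of $j$-th coordinates of the elements of $A$ that extend a given prefix of length $j-1$ occurring in $A$. The **branching measure** on $A$ chooses the coordinates successively, each uniformly in its branch set.

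**Lemma 2.5.** *Colour the nonempty subsets of each $\Omega_j$ with at most $m$ colours. There is $A'\subset A$ with $|A'|\ge m^{-k}|A|$ such that, for each $j$, all branch sets of $A'$ of level $j$ have the same colour.*

*Proof.* Treat $j=k,k-1,\dots,1$ in turn. Partition the current set according to the colour of the level-$j$ branch set, and keep a largest class. This deletes all the elements with certain prefixes of length $j-1$. It therefore leaves the surviving branch sets of levels $\ge j$ unchanged. ∎

## 3. Numerators

All moduli in this section are coprime to $b$.

**Proposition 3.1.** *For each $\varepsilon\in(0,1)$ there is $\lambda\in(0,1)$ such that, for all $q\le T$,*
$$|S\cap\mathbb T[q]|\ll_\varepsilon T^\varepsilon|\Sigma_\lambda(q)|^d.$$

*Proof.* Put $d'=d+\varepsilon/2$. There is $C$ such that, for every $g\in\mathbb N$, the set $S$ meets at most $Cg^{d'}$ of the intervals $[j/g,(j+1)/g)$. Fix a power $B$ of $b$ with $4C\tau(B)\le B^{\varepsilon/2}$, and let
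$$\mathcal L=\{\lfloor B\{y\}\rfloor:y\in S\}\subset\mathbb Z/B.$$
For $g\mid B$, a coset of the subgroup of order $g$ has exactly one element in each interval $[jB/g,(j+1)B/g)$. So it contains at most $Cg^{d'}$ elements of $\mathcal L$.

We may assume that $S\cap\mathbb T[q]$ is nonempty. By Lemma 2.1, there are $h\le h_0$ and $A\subset S\cap\mathbb T[q]$ such that
$$|A|\ge|S\cap\mathbb T[q]|/h_0,\qquad hA\subset\Sigma_c(q).$$
Let $k=\lceil\log_BT\rceil$ and $W(x)=\lfloor B^k\{x\}\rfloor$. The map $W$ is injective on $\mathbb T[q]$. Identify $x\in A$ with the $k$ base-$B$ digits of $W(x)$, *least significant first*. These digits lie in $\mathcal L$, because $bS\subset S$.

Colour $E\subset\mathbb Z/B$ by the subgroup generated by $E-E$, and apply Lemma 2.5. We obtain $A'\subset A$ and a subgroup of some order $g_j$ at each level $j$. Each branch set of level $j$ lies in a coset of that subgroup. With $G=\prod_j g_j$, we get

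$$|A|\le(C\tau(B))^kG^{d'}.\tag{4}$$

Let $\rho<1$ be the maximum of $|\operatorname{avg}_{a\in E}\chi(a)|$ over all $E\subset\mathbb Z/B$ and all characters $\chi$ that are nonconstant on $E$. Fix $s\ge1$ with $\rho^{2s}\le1/B$. Consider the signed sum of independent uniform elements of $2s$ branch sets of level $j$. Exactly $B/g_j$ characters are constant on these sets. By Fourier inversion, the signed sum takes each value modulo $B$ with probability at most $1/g_j+\rho^{2s}\le2/g_j$.

Sample $X_1,\dots,X_{2s}$ independently from the branching measure on $A'$. Let $Y$ be their signed sum, and let $V$ be the signed sum of the integers $W(X_i)$. Once the lowest $j-1$ digits of every $W(X_i)$ are known, a prescribed value of $V$ modulo $B^j$ allows at most one value modulo $B$ for the signed sum of the $j$-th digits. Hence each residue of $V$ modulo $B^k$ has probability at most $2^k/G$.

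A given value of $Y$ allows at most $2s+1$ such residues. So $Y$ takes each value with probability at most $(2s+1)2^k/G$. By Lemma 2.4, $hY\in\Sigma_\lambda(q)$ with probability at least $\lambda=c^{2s}/2$. Multiplication by $h$ is at most $h_0$-to-one, and so $G\ll_\varepsilon2^k|\Sigma_\lambda(q)|$. Now (4) gives
$$|A|\ll_\varepsilon(4C\tau(B))^k|\Sigma_\lambda(q)|^{d'}\ll_\varepsilon T^\varepsilon|\Sigma_\lambda(q)|^d.\qquad∎$$

Define
$$\Sigma_\lambda(u;v)=\{y\in\mathbb T[u]:\ |F(y+z)|\ge\lambda\text{ for some }z\in\mathbb T[v]\}.$$

**Proposition 3.2.** *Given $\gamma,\lambda\in(0,1)$, there are $\lambda'\in(0,1)$ and $p_0$ with the following property. Let $q\le T$. Let $w$ be a squarefree divisor of $q$ whose primes satisfy $p\ge p_0$ and $\ell(p)\ge p^\gamma$. Then there is a factorization $w=w_1w_2$ with*
$$|\Sigma_\lambda(q)|\le T^{\gamma+o(1)}\frac q{w_1},\qquad|\Sigma_{\lambda'}(w_2;w_1)|\ge w_2T^{-o(1)}.$$

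*Proof.* Some coset of $\mathbb T[w]$ contains $m\ge|\Sigma_\lambda(q)|w/q$ points of $\Sigma_\lambda(q)$. The difference of two independent uniform choices among these points lies in $\mathbb T[w]$, and takes each value with probability at most $1/m$. With $\lambda_1=\lambda^2/2$, Lemma 2.4 gives
$$|\Sigma_{\lambda_1}(w)|\ge\lambda_1|\Sigma_\lambda(q)|\,w/q.$$

Write $w=p_1\cdots p_k$ and identify $\mathbb T[w]$ with $\prod_j\mathbb T[p_j]$. Note that $2^k=\tau(w)\le T^{o(1)}$. Colour $E\subset\mathbb T[p_j]$ *large* if $|E|\ge p_j^\gamma$, and *small* otherwise. Apply Lemma 2.5 to $\Sigma_{\lambda_1}(w)$, obtaining $A'$. Let $w_1$ be the product of the primes at small levels, and $w_2$ the product of those at large levels. Then $|\Sigma_{\lambda_1}(w)|\le2^kw_1^\gamma w_2$, which proves the first inequality.

Take $\eta\le\gamma$ as in (B2). Choose $p_0$ so that (B2) applies to $p\ge p_0$ and $p_0^{\eta/2}\ge2$. Put $s=\lceil1/\eta\rceil$. For $1\le i\le 2s$, sample $X_i$ from the branching measure on $A'$ and $n_i$ uniformly modulo $\ell(w)$, all independently. Let $Y=(Y_1,\dots,Y_k)$ be the signed sum of the points $b^{n_i}X_i$.

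Fix a large level $j$ and write $p=p_j$. Let $\mathcal F_j$ record all the $n_i$ and the first $j-1$ coordinates of all the $X_i$. Let $E_i$ be the resulting branch sets, and put $\widehat E(t)=\operatorname{avg}_{y\in E}e(ty)$. By Parseval's identity,
$$\sum_y\mathbb P(Y_j=y\mid\mathcal F_j)^2=\frac1p\sum_{t\bmod p}\prod_{i=1}^{2s}|\widehat E_i(tb^{n_i})|^2.$$
The $n_i$ are independent of the sets $E_i$. For $t\not\equiv0$, (B2) gives
$$\operatorname*{avg}_n|\widehat E_i(tb^n)|^2=\operatorname*{avg}_{y,y'\in E_i}F(t(y-y'))\le p^{-\gamma}+p^{-\eta}\le p^{-\eta/2}.$$
Thus the sum of squared conditional probabilities has expectation at most $1/p+p^{-s\eta}\le2/p$. By Jensen's inequality, $H(Y_j\mid\mathcal F_j)\ge\log(p/2)$.

Let $Y'$ be the projection of $Y$ to $\mathbb T[w_2]$. Since $\mathcal F_j$ determines $Y_1,\dots,Y_{j-1}$, the chain rule gives
$$H(Y')\ge\log w_2-k\log2.$$
Put $\lambda'=\lambda_1^{2s}/2$. By Lemma 2.4, $Y'\in\Sigma_{\lambda'}(w_2;w_1)$ with probability at least $\lambda'$. Therefore
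$$H(Y')\le\log2+\log w_2-\lambda'\log\frac{w_2}{|\Sigma_{\lambda'}(w_2;w_1)|}.$$
Since $k=o(\log T)$, the second inequality follows. ∎

The next result shows that $w_1$ leaves only $T^{o(1)}$ choices for $w_2$.

**Proposition 3.3.** *Fix $\lambda\in(0,1)$. Uniformly in $v\le T$,*
$$\sum_{u\le T,\ (u,b)=1}\frac{|\Sigma_\lambda(u;v)|}{u}\le T^{o(1)}.$$

*Proof.* Fix $\varepsilon\in(0,1)$ and put
$$N=\lceil(\log T)^{1+\varepsilon}\rceil,\qquad r=\Big\lceil\frac{4\log T}{\varepsilon\log\log T}\Big\rceil.$$
Let $\xi=b^{n_1}+\dots+b^{n_r}$, where the $n_i$ are independent and uniform in $\{0,\dots,N-1\}$.

Consider the representations of a given integer as such a sum with $n_1\ge\dots\ge n_r$. Given $n_1,\dots,n_{i-1}$, the remaining sum is known and lies in $[b^{n_i},rb^{n_i}]$. So there are at most $1+\log_br$ choices for $n_i$. Allowing for reordering, we obtain for large $T$
$$\max_a\mathbb P(\xi=a)\le\Big(\frac{r(1+\log_br)}N\Big)^r\le(\log T)^{-\varepsilon r/2}\le T^{-2}.$$
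Let $\xi'$ be a conditionally independent copy of $\xi$, given its residue modulo $v$. Then $\mathbb P(\xi=\xi')\le v\max_a\mathbb P(\xi=a)\le1/T$. Put
$$\Psi(y)=\mathbb E\,e((\xi-\xi')y)=\mathbb E\big|\mathbb E[e(\xi y)\mid\xi\bmod v]\big|^2\ge0.$$

Let $F_N(x)=N^{-1}\sum_{n=0}^{N-1}e(b^nx)$. For $z\in\mathbb T[v]$, the value $e(\xi z)$ depends only on $\xi\bmod v$. By Cauchy–Schwarz,
$$|F_N(y+z)|^{2r}=|\mathbb E\,e(\xi y)e(\xi z)|^2\le\Psi(y).$$
Also $F(x)$ is the average of $F_N(b^nx)$ over a period. Hence each $y\in\Sigma_\lambda(u;v)$ satisfies $\operatorname{avg}_n\Psi(b^ny)\ge\lambda^{2r}$. Multiplication by $b$ permutes $\mathbb T[u]$, so
$$\lambda^{2r}|\Sigma_\lambda(u;v)|\le\sum_{y\in\mathbb T[u]}\Psi(y)=u\,\mathbb P(\xi\equiv\xi'\bmod u).$$

Divide by $u$ and sum over $u\le T$. The event $\xi=\xi'$ contributes at most $1$. Otherwise $0<|\xi-\xi'|\le rb^N$, and Lemma 2.3(a) bounds the number of divisors up to $T$ by $T^{\varepsilon+o(1)}$. Since $\lambda^{-2r}=T^{o(1)}$ and $\varepsilon$ is arbitrary, the proposition follows. ∎

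## 4. Graded denominators

An **$M$-chain** is a sequence $\mathbf L=(L_0,\dots,L_M)$ of positive integers with $L_0\mid L_1\mid\dots\mid L_M$. Repetitions are allowed. Given $T$, we say that $u$ is **graded by $\mathbf L$** if $u=u_1\cdots u_M$, where
$$u_i\le T^{2/M},\qquad u_i\mid b^{L_i}-1,\qquad(u_i,b^{L_{i-1}}-1)=1.$$
The $u_i$ are then pairwise coprime, and coprime to $b$. If $M'\mid M$, grouping consecutive factors shows that $u$ is also graded by the $M'$-chain $(L_{iM/M'})_{0\le i\le M'}$.

**Lemma 4.1.** *Fix $k$. If $X_1,\dots,X_k$ are independent random elements of $\mathbb Q/\mathbb Z$ with denominators at most $T$, then*
$$H(X_1+\dots+X_k)\ge\sum_jH(\operatorname{den}X_j)-o(\log T).$$

*Proof.* By induction, it suffices to show that
$$H(A+X)\ge H(A)+H(\operatorname{den}X)-o(\log T)$$
for independent $A,X$ with denominators at most $T^k$. Put $q=\operatorname{den}X$, $q'=\operatorname{den}A$ and $g=(q,q')$. Independence and the divisor bound give
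$$H(g)\le H(g\mid q)+H(g\mid q')+I(q;q')=o(\log T).$$
Moreover, $q/g$ divides $\operatorname{den}(A+X)$. A further use of the divisor bound gives $H(q\mid A+X)=o(\log T)$. Therefore
$$H(A+X)-H(A)=I(X;A+X)\ge I(q;A+X)=H(q)-o(\log T).\qquad∎$$

**Proposition 4.2.** *For each $\varepsilon\in(0,1)$ there is $M_*$ such that the following holds for all large $T$. For every $M_*$-chain $\mathbf L$ and every $v\le T$, at most $T^\varepsilon$ integers $u$ are graded by $\mathbf L$ and satisfy $(u,v)=1$ and $uv\in\mathcal D(T)$.*

*Proof.* Let $\mathcal U$ be the set of these $u$, and suppose it is nonempty. Choose $u\in\mathcal U$ uniformly, and then choose $X$ uniformly among the points of $S$ with reduced denominator $uv$. Multiplication by $b$ permutes the support of $X$ and preserves its law.

We will construct a signed sum of many copies of $X$ that has small entropy. Lemma 4.1 will then bound $H(\operatorname{den}X)=\log|\mathcal U|$.

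**Constants.** Put
$$s=\lceil2/\varepsilon\rceil,\qquad\kappa=\frac{c^{2s}}{2h_0},\qquad\eta=\frac{\kappa^2}{180s^2},\qquad Q=\lceil2\pi h_0/\eta\rceil.$$
Let $J_0$ be a power of two with
$$J_0\ge\max\{8\varepsilon^{-1}\log Q,\ 36s\log_b(4h_0)\}.$$
Given $J_j$, let $M_j$ be the least power of two with
$$M_j\ge\frac{8h_0J_jb^{4J_j}}{\kappa^2\eta},\tag{5}$$
and put $J_{j+1}=2^{M_j+1}J_j$. Set $j_*=\lceil h_0/\eta^2\rceil$ and $M_*=M_{j_*}$. None of these constants depends on $T$, $v$ or $\mathbf L$.

Let $N$ be the power of two with $\log T\le N<2\log T$. We take $T$ large enough that $J_{j_*}\mid N$.

**Step 1: decorrelation at small entropy cost.** Write $f_{n,h}=e(hb^nX)$. For a function $\Pi$ of $X$ and an integer $t\ge0$, define
$$\mathcal E_t(\Pi)=\frac1N\sum_{n=t}^{t+N-1}\sum_{h=1}^{h_0}\mathbb E\big|\mathbb E[f_{n,h}\mid\Pi]\big|^2.$$
This lies in $[0,h_0]$ and does not decrease when $\Pi$ is refined. Let $\mathcal E(\theta)$ be its maximum over all $\Pi$ with $H(\Pi)\le\theta N$. By invariance of the law of $X$, this maximum does not depend on $t$.

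Put $\theta_j=2\log Q/J_j$. The sequence $\mathcal E(\theta_j)$ is non-increasing, so some $j\le j_*$ satisfies
$$\mathcal E(\theta_j)\le\mathcal E(\theta_{j+1})+\eta^2.$$
Fix this $j$, and write $J=J_j$ and $M=M_j$. Since $M\mid M_*$, we may pass to a subchain. From now on, $(L_0,\dots,L_M)$ is an $M$-chain grading every $u\in\mathcal U$.

For $\sigma\in\{0,1\}^M$, put $t_\sigma=\sum_{i=1}^M\sigma_iL_{i-1}$. Divide the integer interval $[t_\sigma,t_\sigma+N)$ into consecutive **blocks** of length $J$. Let $\mathcal I_\sigma$ be the set of these blocks.

For each $\sigma$, choose $\Pi_\sigma$ attaining $\mathcal E(\theta_{j+1})$ at $t=t_\sigma$. Let $\Pi=(\Pi_\sigma)_\sigma$. Then
$$H(\Pi)\le2^M\theta_{j+1}N=\tfrac12\theta_jN\le\tfrac\varepsilon4\log T,\tag{6}$$
and $\mathcal E_{t_\sigma}(\Pi)\ge\mathcal E(\theta_j)-\eta^2$ for every $\sigma$.

Write $\operatorname{Cov}(f,g)=\mathbb E[(f-\mathbb E[f\mid\Pi])\bar g\mid\Pi]$. We claim that, for every $\sigma$ and every $h\le h_0$,
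$$\operatorname*{avg}_{I\in\mathcal I_\sigma}\ \operatorname*{avg}_{n,n'\in I}\mathbb E|\operatorname{Cov}(f_{n,h},f_{n',h})|\le2\eta.\tag{7}$$

Fix an offset $0\le k<J$, and let $n'=\min I+k$ in each block $I\in\mathcal I_\sigma$. Let $\Pi'$ consist of $\Pi$ and the $N/J$ values $\lfloor Q\{b^{n'}X\}\rfloor$. Then $H(\Pi')\le\theta_jN$, so $\mathcal E_{t_\sigma}(\Pi')-\mathcal E_{t_\sigma}(\Pi)\le\eta^2$. By orthogonality and Cauchy–Schwarz,
$$\operatorname*{avg}_{I\in\mathcal I_\sigma}\ \operatorname*{avg}_{n\in I}\mathbb E\big|\mathbb E[f_{n,h}\mid\Pi']-\mathbb E[f_{n,h}\mid\Pi]\big|\le\eta.$$
By the choice of $Q$, the function $f_{n',h}$ is uniformly within $\eta$ of a $\Pi'$-measurable function of modulus one. Hence
$$\mathbb E|\operatorname{Cov}(f_{n,h},f_{n',h})|\le\eta+\mathbb E\big|\mathbb E[f_{n,h}\mid\Pi']-\mathbb E[f_{n,h}\mid\Pi]\big|.$$
Averaging over $n$, $I$ and $k$ proves (7).

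**Step 2: the signed sum is biased on most blocks.** Given $\Pi$, sample $X^{(1)},\dots,X^{(2s)}$ independently from the conditional law of $X$. Let $Y$ be their signed sum, and put $g_{n,h}=e(hb^nY)$. For every integer $k$,
$$\mathbb E[e(kY)\mid\Pi]=|\mathbb E[e(kX)\mid\Pi]|^{2s}.\tag{8}$$
The function $z\mapsto|z|^{2s}$ is $2s$-Lipschitz on the unit disc. Using (8) with $k=hb^n$, $hb^{n'}$ and $hb^n-hb^{n'}$ therefore gives
$$|\operatorname{Cov}(g_{n,h},g_{n',h})|\le2s\,|\operatorname{Cov}(f_{n,h},f_{n',h})|.$$

Let $G_I$ be the average of $g_{n,h}$ over $n\in I$ and $1\le h\le h_0$. The conditional law of $b^nX$ is supported on $S$. Thus Lemma 2.1, (8) and (7) give, for every $\sigma$,
$$\mathbb E[G_I\mid\Pi]\ge2\kappa,\qquad\operatorname*{avg}_{I\in\mathcal I_\sigma}\mathbb E\big|G_I-\mathbb E[G_I\mid\Pi]\big|^2\le4s\eta.\tag{9}$$

**Step 3: a martingale.** Decompose $X$ into partial fractions as $X_0+X_1+\dots+X_M$, with $X_0\in\mathbb T[v]$ and $X_i\in\mathbb T[u_i]$. Do this for each copy, and take signed sums componentwise. We obtain $Y=Y_0+Y_1+\dots+Y_M$ with $Y_0\in\mathbb T[v]$. For $i\ge1$, the denominator of $Y_i$ is at most $T^{4s/M}$, divides $b^{L_i}-1$, and is coprime to $b^{L_{i-1}}-1$.

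For $0\le i\le M$, let $\mathcal G_i$ be the sigma-algebra generated by $\Pi,Y_0,Y_{i+1},\dots,Y_M$. Thus $\mathcal G_0\supset\dots\supset\mathcal G_M$. The chain rule gives
$$H(Y\mid\Pi)\le\log T+\sum_{i=1}^MH(Y_i\mid\mathcal G_i).\tag{10}$$
Put
$$\mu_i(n,h)=\mathbb E[g_{n,h}\mid\mathcal G_i],\qquad\Delta_i(n,h)=|\mu_{i-1}(n,h)-\mu_i(n,h)|.$$
Martingale increments are orthogonal, so $\sum_i\mathbb E\Delta_i(n,h)^2\le1$ for every $n$ and $h$.

Let $Z_i=(b^{L_{i-1}}-1)Y$. The multiplier annihilates $Y_1,\dots,Y_{i-1}$, so $Z_i$ is $\mathcal G_{i-1}$-measurable. Consequently
$$\mu_{i-1}(n+L_{i-1},h)=e(hb^nZ_i)\,\mu_{i-1}(n,h).$$
It follows that
$$\big|\mu_i(n+L_{i-1},h)-e(hb^nZ_i)\mu_i(n,h)\big|\le\Delta_i(n,h)+\Delta_i(n+L_{i-1},h).\tag{11}$$

Consider the triples $(i,\sigma,I)$ with $1\le i\le M$, $\sigma_i=0$ and $I\in\mathcal I_\sigma$. For each triple define two bad events:

* $\mathcal B$: $|\mu_i(n,h)|<\kappa$ for all $n\in I$ and all $h\le h_0$.
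* $\mathcal B'$: $\Delta_i(n,h)>\frac12\kappa b^{-2J}$ for some $n\in I\cup(I+L_{i-1})$ and some $h\le h_0$.

On $\mathcal B$ we have $|\mathbb E[G_I\mid\mathcal G_i]-\mathbb E[G_I\mid\Pi]|\ge\kappa$. Conditional expectation contracts $L^2$. Hence (9) shows that the average of $\mathbb P(\mathcal B)$ over the triples is at most $4s\eta/\kappa^2$.

Changing $\sigma_i$ from $0$ to $1$ translates the blocks by $L_{i-1}$. By Markov's inequality and (5), the average of $\mathbb P(\mathcal B')$ over the triples is therefore at most
$$\frac{8b^{4J}}{\kappa^2}\operatorname*{avg}_{\sigma\in\{0,1\}^M}\ \operatorname*{avg}_{I\in\mathcal I_\sigma}\sum_{n\in I}\sum_{h\le h_0}\frac1M\sum_{i=1}^M\mathbb E\Delta_i(n,h)^2\le\frac{8h_0Jb^{4J}}{\kappa^2M}\le\eta.$$
Combining the two bounds,
$$\operatorname*{avg}_{(i,\sigma,I)}\mathbb P(\mathcal B\cup\mathcal B')\le5s\eta/\kappa^2.\tag{12}$$

**Step 4: the digits of $Z_i$ are almost determined.** Call $\lfloor b\{b^nz\}\rfloor$ the digit of $z$ at position $n$. Let $D_{i,I}$ be the string of digits of $Z_i$ at the positions in $I+J$.

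Fix a triple and an atom of $\mathcal G_i$ outside $\mathcal B$. Choose $n\in I$ and $h\le h_0$ with $|\mu_i(n,h)|\ge\kappa$ on this atom. Outside $\mathcal B'$, (11) gives
$$\Big|e(hb^nZ_i)-\frac{\mu_i(n+L_{i-1},h)}{\mu_i(n,h)}\Big|\le b^{-2J}.$$
The quotient is constant on the atom. So $b^nZ_i$ is confined to $h$ arcs, each of length at most $b^{-2J}$. This leaves at most $2h_0$ possibilities for the digits at the positions in $[n,n+2J)$, and these positions include $I+J$. Conditioning on whether a bad event occurs, we get
$$H(D_{i,I}\mid\mathcal G_i)\le\log(4h_0)+\mathbb P(\mathcal B\cup\mathcal B')\,J\log b.\tag{13}$$

Put $m=\lceil8s\log_bT/(MJ)\rceil$. For large $T$,
$$m\le\frac{9s\log_bT}{MJ}\le\frac NJ.$$
We claim that $\mathcal G_i$ and any $mJ$ consecutive digits of $Z_i$ determine $Y_i$. Suppose two outcomes in the same atom have $Y_i\ne Y_i'$. For every $n\ge0$, the point
$$b^n(Z_i-Z_i')=b^n(b^{L_{i-1}}-1)(Y_i-Y_i')$$
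is nonzero, because the multiplier is coprime to the denominator of $Y_i-Y_i'$. Its denominator is at most $T^{8s/M}\le b^{mJ}$. So $Z_i$ and $Z_i'$ cannot agree at all the positions in $[n,n+mJ)$. This proves the claim.

Each $\mathcal I_\sigma$ contains at least $N/(2mJ)$ disjoint runs of $m$ consecutive blocks. By the claim and subadditivity of entropy,
$$H(Y_i\mid\mathcal G_i)\le2m\operatorname*{avg}_{I\in\mathcal I_\sigma}H(D_{i,I}\mid\mathcal G_i).$$
Average over $\sigma$ with $\sigma_i=0$, and sum over $i$. By (12), (13) and the choice of $J_0$ and $\eta$,
$$\sum_{i=1}^MH(Y_i\mid\mathcal G_i)\le18s\log T\Big(\frac{\log_b(4h_0)}J+\frac{5s\eta}{\kappa^2}\Big)\le\log T.$$

**Step 5: conclusion.** By (10), $H(Y\mid\Pi)\le2\log T$. On the other hand, Lemma 4.1, applied conditionally on each value of $\Pi$, gives
$$H(Y\mid\Pi)\ge2s\big(\log|\mathcal U|-H(\Pi)\big)-o(\log T).$$
With (6), this yields
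$$\log|\mathcal U|\le\big(1/s+\varepsilon/4+o(1)\big)\log T\le\varepsilon\log T$$
for large $T$. ∎

## 5. Proof of Theorem 3

**Lemma 5.1.** *Fix $M\ge1$. To each $q\in\mathcal D(T)$ one can assign a coprime factorization $q=uv$ and a **type** $(\ell,\mathcal O,\mathbf L)$. Here $\ell=\ell(q)$, $\mathcal O$ is a set of divisors of $\ell$, and $\mathbf L$ is an $M$-chain. The assignment has the following properties.*

*(a) At most $T^{o(1)}$ types occur.*

*(b) $|\mathcal O\cap[1,x]|\ll_{M,\varepsilon}x^\varepsilon$ for all $x\ge1$ and $\varepsilon>0$.*

*(c) Every prime $p\mid v$ divides $\ell$ or satisfies $\ell(p)\in\mathcal O$.*

*(d) $u$ is graded by $\mathbf L$.*

*Proof.* For $p\mid q$, let $q_p$ be the largest power of $p$ dividing $q$. We construct a descending chain $\mathcal C$ of divisors from $\ell$ to $1$, dividing by one prime at each step.

Suppose we have reached $C>1$. Let $\mathcal Q_C$ be the set of primes $p\mid q$ with $\ell(p)\mid C$ and $\ell(p)^M<C$. For each prime power $r^t$ exactly dividing $C$, put
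$$W(r)=\sum_{p\in\mathcal Q_C,\ r^t\mid\ell(p)}\log q_p.$$
Then
$$\sum_{r^t\|C}W(r)\log r^t\le\sum_{p\in\mathcal Q_C}\log q_p\,\log\ell(p)\le\frac{\log T}M\log C.$$
So some $r$ has $W(r)\le(\log T)/M$. Take $C^-=C/r$ as the next member of the chain.

Let $\mathcal O$ be the set of $n$ such that $n\mid C$ and $C\le n^M$ for some $C\in\mathcal C$. An element $n\le x$ of $\mathcal O$ divides a member of $\mathcal C$ that is at most $x^M$. There are at most $1+M\log_2x$ such members, so the divisor bound gives (b).

Let $u$ be the product of the $q_p$ with $p\nmid\ell$ and $\ell(p)\notin\mathcal O$, and let $v=q/u$. Then (c) holds.

Let $p\mid u$. The ratio $\ell(q_p)/\ell(p)$ is a power of $p$ dividing $\ell$, so it equals $1$. Also $\ell(p)>1$, since $1\in\mathcal O$. Hence there is exactly one $C\in\mathcal C\setminus\{1\}$ with $\ell(p)\mid C$ and $\ell(p)\nmid C^-$. Since $\ell(p)\notin\mathcal O$, we have $p\in\mathcal Q_C$, and $p$ is counted in the sum $W(r)$ chosen at that step. Collecting primes according to $C$, we obtain $u=\prod_Cu_C$ with
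$$u_C\le T^{1/M},\qquad u_C\mid b^C-1,\qquad(u_C,b^{C^-}-1)=1.$$

Now group consecutive steps, starting from the bottom of the chain. Close a group as soon as the product of its factors $u_C$ exceeds $T^{1/M}$. Each group has product at most $T^{2/M}$. Since $u\le T$, there are at most $M-1$ closed groups and at most one further group. Their endpoints, padded with repetitions of $\ell$, form an $M$-chain $\mathbf L$ that grades $u$. This proves (d).

For a given $\ell$ there are at most $\ell^2$ chains $\mathcal C$. This follows by induction from $\sum_{r\text{ prime}}r^{-2}<1$. There are at most $\ell^{M+1}$ choices of $\mathbf L$. Thus Lemma 2.2 gives (a). ∎

*Proof of Theorem 3.* We first treat denominators coprime to $b$. Fix a small $\varepsilon>0$. Take $M=M_*$ from Proposition 4.2 and $\lambda$ from Proposition 3.1. Take $\lambda'$ and $p_0$ from Proposition 3.2, with $\gamma=\varepsilon$.

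At the cost of a factor $T^{o(1)}$, we may restrict to those $q\in\mathcal D(T)\cap\mathcal N(\alpha,R)$ that have one fixed type $(\ell,\mathcal O,\mathbf L)$. Write $q=uv$ as in Lemma 5.1. Let $w_0$ be the product of the primes $p\mid v$ that belong to at least one of the following classes.

1. *Primes with $p\mid\ell$ or $p<p_0$.* Their product has at most $T^{o(1)}$ possible values.
2. *Primes with $\ell(p)<p^\varepsilon$.* Up to $x$ there are at most $\sum_{n\le x^\varepsilon}\omega(b^n-1)\ll x^{2\varepsilon}$ such primes. By Lemma 2.3(b), their product has $O(T^{3\varepsilon})$ possible values.
3. *Primes that are $\alpha$-crowded.* At most $R$ of them divide $q$, and each divides $b^\ell-1$. Their product has at most $(1+\ell\log_2b)^R\le T^{o(1)}$ possible values.

So $w_0$ has at most $T^{3\varepsilon+o(1)}$ possible values.

Let $w$ be the product of the remaining primes of $v$, and factor $w=w_1w_2$ by Proposition 3.2. Fix a power of two $U\le T$, and consider those $q$ with $U\le w_1<2U$. By Propositions 3.1 and 3.2, each of them satisfies
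$$|S\cap\mathbb T[q]|\le T^{2\varepsilon+o(1)}(T/U)^d.\tag{14}$$

We count these $q$ by choosing their factors in turn.

* The primes of $w_1$ have orders in $\mathcal O$ and are not $\alpha$-crowded. At most $x^\alpha$ non-crowded primes up to $x$ have a given order: apply the definition to the largest of them. By Lemma 5.1(b), there are $O(x^{\alpha+\varepsilon})$ available primes up to $x$, uniformly in the type. By Lemma 2.3(b), $w_1$ has $O(U^{\alpha+2\varepsilon})$ possible values.
* Given $w_1$, we have $|\Sigma_{\lambda'}(w_2;w_1)|/w_2\ge T^{-o(1)}$. Proposition 3.3 leaves at most $T^{o(1)}$ values of $w_2$.
* Given $w_0w_1w_2$, which is the radical of $v$, Lemma 2.3(a) leaves at most $T^{o(1)}$ values of $v$.
* Given $v$, Proposition 4.2 leaves at most $T^\varepsilon$ values of $u$.

Including the choice of $w_0$, there are at most $U^\alpha T^{6\varepsilon+o(1)}$ such $q$. By (14), they contribute at most
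$$U^\alpha(T/U)^dT^{8\varepsilon+o(1)}\le T^{\max\{d,\alpha\}+8\varepsilon+o(1)}$$
points. Sum over the $O(\log T)$ values of $U$. Since $\varepsilon$ is arbitrary, both assertions follow for denominators coprime to $b$.

Now let $x\in S$ have denominator $q\in\mathcal N(\alpha,R)\cap[1,T]$. Write $q=q_0q'$, where $q_0$ is composed of primes dividing $b$ and $(q',b)=1$. There are at most $T^{o(1)}$ choices of $q_0$.

Write $x=z+y$, with $z\in\mathbb T[q_0]$ and $\operatorname{den}(y)=q'$. If $n$ is a large multiple of $\ell(q')$, then $b^nx=y$, so $y\in S$. Thus $q'\in\mathcal D(T/q_0)\cap\mathcal N(\alpha,R)$, which gives the bound on denominators.

For given $q_0$ and $y$, the coset $y+\mathbb T[q_0]$ is $1/q_0$-separated. It therefore contains $O(q_0^{d+\varepsilon})$ points of $S$. The total number of points is
$$\ll\sum_{q_0}q_0^{d+\varepsilon}(T/q_0)^{\max\{d,\alpha\}+\varepsilon}\le T^{\max\{d,\alpha\}+\varepsilon+o(1)}.\qquad∎$$

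## 6. Proofs of Theorems 1 and 2

**Counting.** Let $S$ be the image of $K$ in $\mathbb T$. It is closed and satisfies $bS\subset S$. If $S=\mathbb T$, then countably many translates of $K$ cover $\mathbb R$, and Baire's theorem gives $K$ an interior point. So $S\ne\mathbb T$.

The box and Hausdorff dimensions of a self-similar set agree [Fa], so $S$ has upper box dimension $d$. The projection $K\to S$ preserves denominators and has fibres of bounded size.

Theorem 3 with $\alpha=1/2$, together with (3), now gives the bound on $N_K(T)$ in Theorem 1. With $\alpha=d$, it shows that $O(T^{d+\varepsilon})$ rationals of $K$ have denominator in $\mathcal N(d,R)\cap[1,T]$.

**Upper bounds.** Suppose that, for every $\varepsilon>0$, there are $O(T^{\beta+\varepsilon})$ permitted rationals of denominator at most $T$. Let $0<\delta<\delta_\psi$. Then $\psi(q)\le q^{-\delta}$ for large $q$, so
$$\sum_{r\text{ permitted}}\psi(\operatorname{den}r)^t<\infty\qquad\text{for }t>\beta/\delta.$$
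By the Hausdorff–Cantelli lemma, the approximable set has dimension at most $\beta/\delta_\psi$. Its dimension is also at most $d$. Take $\beta=\max\{d,1/2\}$ for Theorem 1, and $\beta=d$ for Theorem 2.

**Lower bounds.** These are known [Da], but we include a short proof. It uses only denominators dividing $(b-1)b^k$ for some $k$. Such denominators lie in $\mathcal N(d,R)$ when $R\ge\omega(b-1)$.

We use the following case of the mass transference principle [BV, Theorem 3]. *Let $K'$ be compact and Ahlfors regular of dimension $d'>0$. Suppose the balls $B(x_i,\rho_i)$ have centres in $K'$, satisfy $\rho_i\to0$, and cover every point of $K'$ infinitely often. Then $\dim_H\limsup_iB(x_i,\rho_i^\delta)\ge d'/\delta$ for every $\delta>1$.*

Let $D=\operatorname{diam}K$ and $B=b^n$, with $n$ large. The $n$-fold compositions of the $f_i$ have the form $x\mapsto(x+P)/B$ with $P\in\mathbb Z$. At least $B^d$ distinct values of $P$ occur, since the similarity dimension bounds $d$ from above.

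Choose a maximal set of these values that has pairwise differences greater than $D$ and contains the value belonging to $f_1^n$. It has at least $B^d/(2D+1)$ elements. The corresponding maps send the convex hull of $K$ to disjoint subintervals of itself. Their attractor $K'\subset K$ is therefore Ahlfors regular, and its dimension $d'$ tends to $d$ as $n\to\infty$. It contains the fixed point $r_0=a_1/(b-1)$ of $f_1$.

Let $\mathcal R_k\subset K'$ be the set of images of $r_0$ under $k$-fold compositions of the chosen maps. Their denominators divide $(b-1)B^k$, and the closed balls $B(r,DB^{-k})$ with $r\in\mathcal R_k$ cover $K'$.

We may assume that $\delta_\psi<\infty$. Take $\delta>\delta'>\max\{1,\delta_\psi\}$. There are infinitely many $Q$ with $\psi(Q)\ge Q^{-\delta'}$. For each large such $Q$, choose $k$ with $B^{k+1}\le Q<B^{k+2}$. By monotonicity, every $r\in\mathcal R_k$ satisfies
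$$\psi(\operatorname{den}r)\ge B^{-(k+2)\delta'}\ge(DB^{-k})^\delta.$$
Apply mass transference along these values of $k$. The resulting limsup set has dimension at least $d'/\delta$. Each of its irrational points is $\psi$-approximated by infinitely many distinct permitted rationals. Letting $n\to\infty$ and $\delta\downarrow\max\{1,\delta_\psi\}$ proves the lower bounds, and completes the proofs of Theorems 1 and 2. ∎

## 7. Small multiplicative order alone does not suffice

The conditional proof of (1) in [Da] assumes [Da, Conjecture 1.4]. This states that, for every non-increasing $f\to0$, only $x^{o(1)}$ integers $q\le x$ coprime to $b$ have $\ell(q)\le q^{f(q)}$. A classical construction of Erdős shows that it fails.

There is $A>1$ such that $y^{A-o(1)}$ primes $p\le y^A$ have $p-1$ free of prime factors greater than $y$ ([Er]; see also [AGP]). Take $y=\log x/\log\log x$. All these numbers $p-1$ divide a single integer
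$$L\le y^{A\pi(y)}=x^{O(1/\log\log x)}.$$
Form the products $q$ of $k=\lfloor\log x/(A\log y)\rfloor$ distinct such primes not dividing $b$. There are at least $(y^{A-o(1)}/k)^k=x^{1-1/A-o(1)}$ of them. Each satisfies $x^{1/A-o(1)}=k!\le q\le x$, and hence
$$\ell(q)\le L\le q^{O(1/\log\log q)}.$$

So the period bound of Lemma 2.2 leaves a positive power of $T$ candidate denominators. This is why Sections 3 and 4 use more information about $S$ than the periods of its points.
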